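# Keplerian shear for arbitrary fibres, without a Rajchman hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boos and Saussol proved that a flow on a bundle of tori or compact Lie groups has Keplerian shear exactly when certain measures are Rajchman. We show that, in any sufficiently nonlinear analytic family of speeds, shear holds automatically outside a small set of parameters, whatever the fibres are. In one-parameter families, if the base measure has dimension at least $s$, the exceptional parameters have Hausdorff dimension at most $1-s$. As an application, the geodesic flow of a translation surface has Keplerian shear outside a zero-dimensional subset of every Teichmüller disc.

## 1. Introduction

A probability-preserving flow $(\phi_t)$ with invariant σ-algebra $\mathcal I$ has *Keplerian shear* if $f\circ\phi_t\to\mathbb E(f\mid\mathcal I)$ weakly in $L^2$ as $t\to\infty$, for every $f\in L^2$. A finite measure on $\mathbb R$ is *Rajchman* if its Fourier transform vanishes at infinity.

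### Previous results

* Thomine [Th] introduced the notion. He proved shear for torus bundles $(x,y)\mapsto(x,y+tv(x))$ with absolutely continuous base measure and nondegenerate $C^1$ velocity $v$. He also treated certain families of suspension flows.
* The main theorem of Boos and Saussol [BS1, Theorem 4.2] allows measurable $v$ and singular base measures. Shear holds if and only if, for each nonzero integer vector $\xi$, the law of $\langle\xi,v\rangle$ restricted to $\mathbb R\setminus\{0\}$ is Rajchman. They extend this to compact Lie group fibres.
* In [BS2] they prove shear for a particular family of Chacon transformations.
* Boshernitzan's conjecture, as stated in [Th], is that the geodesic flow of every compact translation surface has Keplerian shear. The best general result I know is due to Chaika and Hubert [CH]. For almost every surface in each Teichmüller disc, it gives convergence along a set of times of density one.

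The criterion of [BS1] needs group fibres, and it leaves the Rajchman property to be verified. We remove both requirements, at the price of a small exceptional set of speeds.

### New results

Let $(\phi_t)$ be **any** measurable measure-preserving flow on a standard probability space $(\Omega,\mu)$. Let $h:\Omega\to H$ be a measurable invariant function with values in an open interval, and put $\nu=h_*\mu$. Write $\dim\nu\ge s$ if $\nu$ vanishes on Borel sets of Hausdorff dimension less than $s$.

Let $Z\subset\mathbb R^N$ be open and connected, and let $w:Z\times H\to(0,\infty)$ be real analytic. Define
$$\phi^z_t(\omega)=\phi_{t\,w(z,h(\omega))}(\omega),\qquad E=\{z\in Z:\ \phi^z\text{ does not have Keplerian shear}\}.$$

We say that $w$ has *infinite rank* if it is not a finite sum of products $a_i(z)b_i(h)$. An example is $e^{zh}$. We say that $w$ is *strongly independent* if, for all distinct $z_1,\dots,z_m\in Z$, the $m(N+1)$ functions $w(z_i,\cdot)$ and $\partial_lw(z_i,\cdot)$ are linearly independent. Here $\partial_1,\dots,\partial_N$ are the partial derivatives in $z$.

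**Theorem 1.**

(a) If $N=1$, $w$ has infinite rank and $\dim\nu\ge s>0$, then $\dim_HE\le1-s$.

(b) If $w$ is strongly independent and $\nu$ is absolutely continuous, then $\dim_HE=0$, for any $N$.

In the setting of [BS1] we also obtain rates. A measure is *$s$-Frostman* if balls of radius $r$ have mass $O(r^s)$.

**Corollary 2.** Let $v$ and $h$ be measurable functions on a probability space, with values in $\mathbb R^n$ and $\mathbb R$. Suppose the law of $h$ has dimension at least $s>0$. For all $z\in\mathbb R$ outside a set of dimension at most $1-s$:

(i) the velocity $e^{zh}v$ satisfies the Rajchman condition of [BS1] for all $\xi$;

(ii) if $h$ is bounded with $s$-Frostman law, the law of $e^{zh}\langle\xi,v\rangle$ has polynomial Fourier decay for every $\xi\in\mathbb Z^n$ such that $|\langle\xi,v\rangle|$ is bounded away from $0$ and $\infty$.

**Corollary 3.** A flow admits a measurable invariant speed $u>0$ such that $\omega\mapsto\phi_{tu(\omega)}(\omega)$ has Keplerian shear if and only if it is mixing on every atom of $\mathcal I$. In that case $u$ can be taken uniformly as close to $1$ as desired.

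Now let $X$ be a compact connected translation surface of area one. For $z=a+ib$ in the upper half-plane $\mathbb H$, put
$$X_z=g_zX,\qquad g_z=b^{-1/2}\begin{pmatrix}1&-a\\0&b\end{pmatrix}.$$
Up to rotation, these are all the surfaces in the $SL_2(\mathbb R)$-orbit of $X$. Let $\Phi^\theta_t$ be the unit-speed flow on $X_z$ in direction $\theta$.

**Theorem 4.** For every $X$, and all $z\in\mathbb H$ outside a set of Hausdorff dimension zero, the geodesic flow of $X_z$ has Keplerian shear. That is, for all $f,g\in L^2(X_z\times S^1)$,
$$\iint f(\Phi_t^\theta x,\theta)\,g(x,\theta)\,dx\,d\theta\ \xrightarrow[t\to\infty]{}\ \int\Big(\int f\,dx\Big)\Big(\int g\,dx\Big)d\theta .$$
Likewise, if $P$ is a polygon with horizontal and vertical sides, the billiard flow in $\operatorname{diag}(1,b)P$ has Keplerian shear for all $b>0$ outside a set of dimension zero.

For Keplerian shear this improves [CH] in two ways: there are no exceptional times, and "measure zero" becomes "dimension zero". We can also remove the exceptional radii from their theorem on circle averages, for any prescribed centre.

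**Theorem 5.** Let $x\in X$ be a regular point. For all $z\in\mathbb H$ outside a set of dimension at most $1$, and all continuous $f$,
$$\frac1{2\pi}\int_0^{2\pi}f(\Phi_t^\theta x)\,d\theta\xrightarrow[t\to\infty]{}\int_{X_z}f.$$

We do not prove Boshernitzan's conjecture for every surface. The exceptional set in Theorem 5 depends on $x$, whereas [CH] treats all centres at once. Section 7 shows that "dimension zero" in Theorem 1 cannot be replaced by "countable", and that "positive dimension" cannot be replaced by "non-atomic". I do not know whether $1-s$ is optimal for $s<1$.

**Method.** We use Vinogradov's bilinear method, in a form close to the double large sieve [BI]. The mean value estimate comes from decoupling [BDG], iterated in the manner of Pramanik and Seeger [PS]; compare its use for restricted projections in [GGW]. Viewing the $SL_2(\mathbb R)$-action as a direction-dependent change of speed is an idea from [CH].

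## 2. Reduction to an oscillatory integral

Write $e(u)=e^{2\pi iu}$. For a finite positive measure $M$ on $H\times\mathbb R$, put
$$C_M(z,t)=\int e\big(t\lambda w(z,h)\big)\,dM(h,\lambda).$$
When $N=1$, put $\tau_n=\det(\partial_z^i\partial_h^jw)_{0\le i,j\le n}$. The following estimate is proved in Sections 3–5.

**Proposition 6.** Let $Z_0\subset Z$ be a closed cube and $H_0\subset H$ a compact interval. Let $\kappa$ be a $\sigma$-Frostman probability on $Z_0$. Let $M$ be a probability on $H_0\times[1,2]$ with $s$-Frostman first marginal. Assume one of the following:

(a) $N=1$, $s+\sigma>1$, and $\tau_0,\dots,\tau_d$ have no zero on $Z_0\times H_0$, where $d=d(s,\sigma)$ is defined in Section 4;

(b) $s=1$, $\sigma>0$, and $w$ is strongly independent.

Then there is $c>0$ such that
$$\int\sup_{T\le t\le2T}|C_M(z,t)|\,d\kappa(z)\lesssim T^{-c}\qquad(T\ge1).$$

Multiply by $T^{c/2}$ and sum over $T=2^n$. It follows that $C_M(z,\cdot)$ decays polynomially for $\kappa$-almost every $z$. The set of $z$ where polynomial decay fails is Borel. By Frostman's lemma, a Borel set of dimension greater than $\sigma$ carries a $\sigma$-Frostman probability. So under either hypothesis,
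$$\dim_H\{z\in Z_0:\ C_M(z,\cdot)\text{ does not decay polynomially}\}\le\sigma.\tag{1}$$

The next fact is classical.

**Lemma 7.** If $N=1$ and $w$ has infinite rank, no $\tau_n$ vanishes identically.

*Proof.* We have $\tau_0=w>0$. Suppose that $\tau_{n-1}(z_0,h_0)\ne0$ and $\tau_n\equiv0$. For $z$ near $z_0$, the analytic functions $\partial_z^iw(z,\cdot)$, $0\le i\le n$, have zero Wronskian, so they are linearly dependent. The first $n$ are independent. Hence
$$\partial_z^nw(z,\cdot)=\sum_{i<n}c_i(z)\,\partial_z^iw(z,\cdot),$$
and the $c_i$ are continuous by Cramer's rule at $h_0$. All the functions $w(\cdot,h)$ therefore solve the same linear differential equation near $z_0$. By analyticity they span a finite-dimensional space of functions on $Z$, a contradiction. ∎

**Proposition 8.** Let $M$ be a finite measure on $H\times(\mathbb R\setminus\{0\})$ whose first marginal is absolutely continuous with respect to $\nu$. The set of $z$ with $C_M(z,t)\not\to0$ has dimension at most $1-s$ in case (a) of Theorem 1, and dimension zero in case (b).

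*Proof.* Call $z$ *good* for $M$ if $C_M(z,t)\to0$. If $M=\sum_iM_i$ and $z$ is good for every $M_i$, then $z$ is good for $M$, by dominated convergence. So we may cut $M$ into countably many pieces. Cutting $\lambda$ dyadically, then rescaling time and conjugating if necessary, we may assume $\lambda\in[1,2]$.

In case (b) we may also assume that the marginal has compact support and bounded density. Cover $Z$ by countably many cubes, apply (1), and let $\sigma\downarrow0$.

In case (a), fix $\sigma\in(1-s,1)$ and $s_0\in(1-\sigma,s)$. The lower local dimension of the marginal is at least $s$ almost everywhere. After another countable decomposition, we may therefore assume that the marginal is $s_0$-Frostman.

Let $\tau=\tau_0\cdots\tau_d$ with $d=d(s_0,\sigma)$. By Lemma 7 and analyticity, $\tau(z,\cdot)\equiv0$ for only countably many $z$. Discard these. For each closed rational rectangle $Z_0\times H_0$ on which $\tau$ has no zero, also discard the $z\in Z_0$ that are not good for $M|_{H_0\times[1,2]}$. By (1), the discarded set has dimension at most $\sigma$.

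For a remaining $z$, the zeros of $\tau(z,\cdot)$ are countable. So, up to a countable set, $H$ is a union of non-overlapping intervals $H_0$ coming from such rectangles with $z\in Z_0$. The marginal has no atoms, so $z$ is good for $M$. Let $\sigma\downarrow1-s$. ∎

**Proof of Theorem 1.** Disintegrate $\mu=\int\mu_h\,d\nu(h)$ into invariant measures. For $f\in L^2(\mu)$, let $m_h$ be the spectral measure of $f$ for $(\phi,\mu_h)$, and put $M_f=\int\delta_h\otimes m_h\,d\nu(h)$. Then
$$\langle f\circ\phi_t^z,f\rangle=C_{M_f}(z,t).$$
The first marginal of $M_f$ is absolutely continuous with respect to $\nu$. If $f\perp L^2(\mathcal I)$, then $M_f\{\lambda=0\}=0$ by the mean ergodic theorem.

Apply Proposition 8 to a countable dense subset of $L^2(\mathcal I)^\perp$. Outside the union of the exceptional sets, density and polarization give $f\circ\phi^z_t\to0$ weakly for all $f\perp L^2(\mathcal I)$. The functions in $L^2(\mathcal I)$ are fixed by $\phi^z$. Hence they are exactly its invariant functions, and $\phi^z$ has Keplerian shear. ∎

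**Proof of Corollary 2.** For each $\xi$, let $M$ be the law of $(h,\langle\xi,v\rangle)$ restricted to $\{\lambda\ne0\}$. Proposition 8 gives (i). For $w=e^{zh}$ one has $\tau_n=0!\,1!\cdots n!\,e^{(n+1)zh}$, which never vanishes. In (ii) only finitely many dyadic ranges of $\lambda$ occur, so (1) applies for every $\sigma>1-s$. ∎

**Proof of Corollary 3.** On an atom of $\mathcal I$, the speed $u$ is constant and shear means mixing. This gives necessity. Conversely, take $u=1$ on the atoms. The non-atomic part carries an invariant function $h$ with uniform law on $(0,1)$. There take $u=e^{zh}$ with $z\notin E$ small. Shear passes to countable disjoint unions of invariant sets. ∎

## 3. A mean value estimate

We use the decoupling theorem of Bourgain, Demeter and Guth [BDG] in its Fourier-support form; see also [GLYZ].

**Decoupling theorem.** Let $k,R\ge1$ be integers and let $\varepsilon>0$. Suppose that, for $1\le i\le R$, the function $f_i$ on $\mathbb R^k$ has Fourier support in the $R^{-k}$-neighbourhood of $\{(v,\dots,v^k):\frac{i-1}R\le v\le\frac iR\}$. Then
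$$\Big\|\sum_if_i\Big\|_{k(k+1)}^2\le C_{k,\varepsilon}R^\varepsilon\sum_i\|f_i\|_{k(k+1)}^2 .$$

This inequality is invariant under invertible linear changes of variables. By Fubini and Minkowski, it remains true if we add variables whose frequencies are unconstrained.

Fix $d\ge1$, $s\in(0,1]$, $\eta>0$ and $A\ge1$, and put $p=d(d+1)$. In this section we are given:

* numbers $T=T_0\ge T_1\ge\dots\ge T_d\ge1$, with $\Pi=T_1\cdots T_d$;
* a curve $\Gamma=(\Gamma_0,\dots,\Gamma_d)$ on $[0,1]$ with $\|\Gamma_j-y^j\|_{C^{d+1}}\le AT^{-\eta}$;
* a measure $\nu_0$ on $[0,1]$ with $\nu_0(I)\le A|I|^s$ for all intervals $I$.

Implied constants are uniform in these three data.

**Lemma 9.** Let $F_y(u)$ be jointly measurable, with $|F_y|\le1$ and $\operatorname{supp}\widehat{F_y}\subset[1,2]$. Put
$$S(x)=\int F_y\Big(\sum_{j=0}^dT_jx_j\Gamma_j(y)\Big)d\nu_0(y).$$
Then $\int_Q|S|^p\lesssim_\varepsilon T^\varepsilon\Pi^{-s}$ for every unit cube $Q\subset\mathbb R^{d+1}$ and every $\varepsilon>0$.

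*Proof.* Translating each $F_y$, we may centre $Q$ at $0$. Fix $0<\theta\le\eta/(d+1)$ and put $R=\lceil T^\theta\rceil$. We may assume $T$ is large. It suffices to prove the bound $O_\theta(R^{C}\Pi^{-s})$ with $C$ depending only on $d$, and then to take $\theta$ small.

A smooth partition of unity in frequency splits $F_y$ into $O(R^{d+1})$ uniformly bounded pieces. So we may assume that all the $F_y$ have spectrum within $R^{-d-1}$ of a single $\lambda_0\in[1,2]$.

Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\widehat\psi\subset[-1,1]$. For an interval $I$ and $u\in\mathbb R^{d+1}$, put
$$S_I(u)=\prod_j\psi(u_j/T_j)\int_IF_y(u\cdot\Gamma(y))\,d\nu_0(y).$$
Norms are taken with respect to $du/(T_0\cdots T_d)$. We must bound $\|S_{[0,1]}\|_p^p$. For $2\le q\le\infty$,
$$\|S_I\|_q\lesssim\nu_0(I)\lesssim(\nu_0(I)|I|^s)^{1/2}.\tag{2}$$
The frequencies of $S_I$ have the form $\lambda\Gamma(y)+\beta$, with $y\in\bar I$, $|\lambda-\lambda_0|\le R^{-d-1}$ and $|\beta_j|\le1/T_j$.

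*One step.* For $m\ge0$, let $k_m$ be the largest $k\in\{1,\dots,d\}$ such that
$$R^{(m+1)k+1}\le T_k,$$
and let $k_m=0$ if there is none. The admissible $k$ form an initial segment, and $k_m$ is nonincreasing in $m$. Let $m_*\le1/\theta$ be the first index with $k_m=0$. Put $p_m=k_m(k_m+1)$.

Let $m<m_*$, $k=k_m$ and $\delta=R^{-m}$, and let $I=[y_0,y_0+\delta]$ be an $R$-adic interval. A superscript $[k]$ will denote the coordinates $0,\dots,k$. The matrix $P=(\Gamma_i^{(j)}(y_0)/j!)_{0\le i,j\le k}$ is within $O(T^{-\eta})$ of a bounded unitriangular matrix, so $P^{-1}$ is bounded. Put $L=\lambda_0^{-1}\operatorname{diag}(\delta^{-j})P^{-1}$.

The derivative of order $k+1$ of $\Gamma^{[k]}$ is $O(T^{-\eta})$. By Taylor's formula, for $0\le v\le1$,
$$L\big(\lambda\Gamma(y_0+\delta v)+\beta\big)^{[k]}=(1,v,\dots,v^k)+O\big(R^{-d-1}+T^{-\eta}+\delta^{-k}T_k^{-1}\big).$$
The error is $O(R^{-k-1})$. Decoupling in the coordinates $1,\dots,k$ therefore gives
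$$\|S_I\|_{p_m}^2\lesssim R^\theta\sum_{I'}\|S_{I'}\|_{p_m}^2,\tag{3}$$
where $I'$ runs over the $R$ children of $I$.

*Iteration.* We claim that, for $R$-adic $I$ of length $R^{-m}$ and $\max(2,p_m)\le q\le p$,
$$\|S_I\|_q^q\lesssim(\nu_0(I)|I|^s)^{q/2}\prod_{m\le n<m_*}R^{(\theta-s)p_n/2}.\tag{4}$$
For $m=m_*$ this is (2). For $m<m_*$, insert into (3) the claim for the children with $q=p_m$, and use
$$\sum_{I'}\nu_0(I')|I'|^s=R^{-s}\nu_0(I)|I|^s.$$
This proves (4) for $q=p_m$. The $L^\infty$ bound in (2) extends it to larger $q$.

Finally, $\theta\sum_np_n\le p$, and
$$\sum_n\frac{p_n}2=\sum_{j=1}^dj\,\#\{n:k_n\ge j\}\ge\sum_{j=1}^d(\log_RT_j-1-j).$$
So (4), with $m=0$ and $q=p$, gives the required bound. ∎

Let $V$ be a random vector in $\mathbb R^{d+1}$, and let $q=2k$ be even. With independent copies $V^1,\dots,V^q$, put $W=V^1+\dots+V^k-V^{k+1}-\dots-V^{q}$ and
$$\Theta_q(V)=\sup_x\ \mathbb P\big(|W_j-x_j|\le1/T_j\text{ for }0\le j\le d\big).$$

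**Lemma 10.** Let $M_0$ be a positive measure on $[0,1]\times[1,2]$ with first marginal $\nu_0$, and put
$$S(x)=\int e\Big(\lambda\sum_jT_jx_j\Gamma_j(y)\Big)dM_0(y,\lambda).$$

(i) If $|V|\le A$, then $(\mathbb E|S(V)|)^{pq}\lesssim_{q,\varepsilon}T^{1+\varepsilon}\,\Pi^{1-s}\,\Theta_q(V)$.

(ii) Suppose that $M_0$ is a probability and that $(y,\lambda)$ has law $M_0$. Let $V_j=c_j\lambda\Gamma_j(y)$, where for each $j$ either $|c_j|\ge1/A$ or $T_j=1$. Then $\Theta_p(V)\lesssim_\varepsilon T^\varepsilon\Pi^{-s}$.

*Proof.* Disintegrating $M_0$ over $y$ shows that Lemma 9 applies to $S$. Up to a constant factor, it also applies to each normalized derivative
$$S_\alpha=\prod_j(T_j^{-1}\partial_{x_j})^{\alpha_j}S,\qquad\alpha\in\{0,1\}^{d+1}.$$

(i) Write $|S|=bS$ with $|b|=1$. Apply Fubini and Hölder, and expand the $q$-th power:
$$(\mathbb E|S(V)|)^q\lesssim\int\Big|\mathbb E\Big[b(V)\,e\Big(\lambda\sum_jT_jV_j\Gamma_j(y)\Big)\Big]\Big|^qdM_0\le\mathbb E|S(W)|.$$
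Cover the bounded range of $W$ by a grid of boxes $B$ with sides $1/T_j$. The fundamental theorem of calculus in each variable gives
$$\sup_B|S|^p\lesssim T\,\Pi\sum_\alpha\int_B|S_\alpha|^p.$$
Hence, by Lemma 9,
$$(\mathbb E|S(W)|)^p\le\Theta_q(V)\sum_B\sup_B|S|^p\lesssim\Theta_q(V)\,T^{1+\varepsilon}\Pi^{1-s}.$$

(ii) First let all $c_j=1$. Choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]^{d+1}$ and with $\widehat\chi$ compactly supported. The probability in the definition of $\Theta_p(V)$ is at most
$$\mathbb E\,\chi\big((T_j(W_j-x_j))_j\big)\le\int|\widehat\chi(u)|\,|S(u)|^p\,du\lesssim T^\varepsilon\Pi^{-s}.$$
For general $c_j$, the event confines the $j$-th coordinate of the unscaled sum to $O(1)$ intervals of length $1/T_j$. When $T_j=1$, this holds because that sum is bounded. The same estimate follows. ∎

## 4. Proof of Proposition 6(a)

Rescale so that $Z_0=H_0=[0,1]$, and assume $T$ is large. Choose a Borel function $t(z)\in[1,2]$ such that the supremum in the proposition is attained at $Tt(z)$. Put
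$$\gamma=\frac{s+\sigma-1}3,\qquad n_0=\lceil6/\gamma\rceil,\qquad\eta=\frac\gamma{12n_0},\qquad d=\lceil1/\eta\rceil.$$
Let $s'=s-\gamma$ and $\sigma'=\sigma-\gamma$. Both are positive, and $s'+\sigma'=1+\gamma$.

**Step 1: localization.** Let $\rho_0$ be the largest power of $2$ not exceeding $T^{-\eta}$. Start with $\nu'$ equal to the first marginal of $M$. As long as some dyadic interval of length $\rho_0$ has $\nu'$-mass at least $\rho_0^2$, do the following. Choose a dyadic interval $I$ of length at most $\rho_0$ maximizing $\nu'(I)/|I|^{s'}$, record the piece $\nu'|_I$, and remove it from $\nu'$.

The supremum of these ratios is at least $\rho_0^2$, while each ratio is $O(|I|^\gamma)$. So the maximum is attained, and
$$T^{-3\eta/\gamma}\le|I|\le T^{-\eta}.\tag{5}$$
For fixed $T$, each piece has mass bounded below, so the process stops. It leaves total mass at most $\rho_0$. By maximality, each piece, normalized and rescaled to $[0,1]$, gives every interval $I'$ mass at most $4|I'|^{s'}$.

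This decomposes $M$ according to its first coordinate. Decompose $\kappa$ in the same way, with exponent $\sigma'$. It now suffices to prove
$$\int|C_{M'}(z,Tt(z))|\,d\kappa'(z)\lesssim T^{-1/p^2}\tag{6}$$
uniformly over the normalized pieces $\kappa'$ and $M'$. Let their intervals be $[z_0,z_0+\rho_1]$ and $[h_0,h_0+\rho_2]$, and put $\rho=\rho_1\rho_2$.

**Step 2: diagonalizing the phase.** Put $w_0(\alpha,\beta)=w(z_0+\alpha,h_0+\beta)$. Given $w_j$, set $D_j=w_j(0,0)$. If $D_j\ne0$, define $w_{j+1}$ by
$$w_j(\alpha,\beta)-\frac{w_j(\alpha,0)\,w_j(0,\beta)}{D_j}=\alpha\beta\,w_{j+1}(\alpha,\beta).$$
The left side vanishes on both axes. Thus $w_{j+1}$ is smooth, being an average of the mixed derivative of the left side. After $n$ steps,
$$w_0=\sum_{j<n}(\alpha\beta)^j\frac{w_j(\alpha,0)\,w_j(0,\beta)}{D_j}+(\alpha\beta)^nw_n .$$

This identity factors the matrix of Taylor coefficients of $w_0$, of order at most $n$ in each variable, as $\operatorname{diag}(D_0,\dots,D_n)$ between two unitriangular matrices. Therefore
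$$\tau_n(z_0,h_0)=(0!\cdots n!)^2D_0\cdots D_n.$$
By hypothesis and compactness, $|D_0|,\dots,|D_d|$ are bounded above and below, uniformly in $(z_0,h_0)$. So $w_0,\dots,w_{d+1}$ are all defined, with uniform bounds on their derivatives of each fixed order.

Put
$$\widetilde\Gamma_j(x)=x^j\,\frac{w_j(\rho_1x,0)}{D_j},\qquad\Gamma_j(y)=y^j\,\frac{w_j(0,\rho_2y)}{D_j}.$$
Both curves satisfy the hypothesis of Section 3. Since $T\rho^{d+1}\le T^{-1}$, for $x,y\in[0,1]$ we have
$$Tw(z_0+\rho_1x,h_0+\rho_2y)=\sum_{j=0}^dT\rho^jD_j\,\widetilde\Gamma_j(x)\Gamma_j(y)+O(T^{-1}).$$

**Step 3: conclusion.** Put $T_j=\max(1,T\rho^j)$. Let $z=z_0+\rho_1x$ have law $\kappa'$, and set
$$V_j=\frac{T\rho^jD_j}{T_j}\,t(z)\,\widetilde\Gamma_j(x).$$
Let $S$ be the function of Lemma 10 for $\Gamma$ and the rescaled measure $M'$. The left side of (6) equals $\mathbb E|S(V)|+O(T^{-1})$.

Lemma 10(ii), applied to $\widetilde\Gamma$ and the law of $(x,t(z))$, gives $\Theta_p(V)\lesssim T^\varepsilon\Pi^{-\sigma'}$. Lemma 10(i) then gives
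$$(\mathbb E|S(V)|)^{p^2}\lesssim T^{1+2\varepsilon}\Pi^{1-s'-\sigma'}=T^{1+2\varepsilon}\Pi^{-\gamma}.$$
By (5), $\rho\ge T^{-1/(2n_0)}$. Hence $T_j\ge T^{1/2}$ for $j\le n_0$, and so $\Pi^\gamma\ge T^{n_0\gamma/2}\ge T^3$. Taking $\varepsilon=1/2$ proves (6). ∎

## 5. Proof of Proposition 6(b)

We use two standard facts about functions that are real analytic near a compact box $K$.

* Their germs along $K$ form a Noetherian ring (Frisch [Fr]).
* If every zero of $G$ in $K$ is a zero of $g$, then $|G|\gtrsim|g|^{L}$ on $K$ for some $L$ (the Łojasiewicz inequality [BM, Theorem 6.4]).

**Lemma 11.** Under hypothesis (b), there are integers $\ell,k\ge1$ with the following property. Let $h_0\in H_0$, let $t:Z_0\to[1,2]$ be Borel, and put $J(z)=(\partial_h^jw(z,h_0)/j!)_{0\le j\le\ell}$. If $z_1,\dots,z_k$ are independent with law $\kappa$, then for every ball $B$ of radius $\delta\le1$,
$$\mathbb P\Big(\sum_{i=1}^kt(z_i)J(z_i)\in B\Big)\lesssim\delta^4,$$
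uniformly in $h_0$, $t$ and $B$.

*Proof.* Fix $m\ge2$ with $m\sigma\ge10$. Let $G_\ell(z_1,\dots,z_m,h_0)$ be the Gram determinant of the $m(N+1)$ vectors $J(z_i),\partial_lJ(z_i)\in\mathbb R^{\ell+1}$. It is analytic, and its zero set decreases with $\ell$.

If the $z_i$ are distinct, strong independence and analyticity show that $G_\ell\neq0$ at this point for large $\ell$. By Noetherianity, the ideal generated by all the $G_\ell$ along $Z_0^m\times H_0$ is generated by finitely many of them. So we can fix one $\ell\ge1$ such that, on this box, $G_\ell$ vanishes only where two of the $z_i$ coincide.

Consider the map
$$\Psi\big((z_i,t_i)_{i\le m}\big)=\sum_{i\le m}t_iJ(z_i)\qquad\text{on }(Z_0\times[1,2])^m.$$
The columns of $D\Psi$ are the vectors $J(z_i)$ and $t_i\partial_lJ(z_i)$. Apply the Łojasiewicz inequality to $G_\ell$ and $\prod_{i<j}|z_i-z_j|^2$. We obtain $L\ge1$ such that the least singular value of $D\Psi$ is $\gtrsim r^L$ whenever the $z_i$ are $r$-separated, for $r\le1$.

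Take $r=\delta^\theta$ with $\theta=1/(2Lm(N+1))$. Cut the domain of $\Psi$ into $O(\delta^{-1/2})$ boxes of diameter at most $cr^L$, where $c$ is a small constant. The second derivatives of $\Psi$ are bounded. So if $\zeta,\zeta'$ lie in one box and the points $z_i$ of $\zeta$ are $r$-separated, then
$$|\Psi(\zeta)-\Psi(\zeta')|\gtrsim r^L|\zeta-\zeta'|.$$
Within each box, the $r$-separated configurations mapped into a given $\delta$-ball thus form a set of diameter $O(\delta r^{-L})=O(\delta^{1/2})$. By the Frostman condition, for every $\delta$-ball $B'$,
$$\mathbb P\Big(z_1,\dots,z_m\text{ are $r$-separated and }\sum_{i\le m}t(z_i)J(z_i)\in B'\Big)\lesssim\delta^{-1/2}\delta^{m\sigma/2}\le\delta^4.\tag{7}$$

Choose $k$ with $\theta\sigma(k-m)\ge4$. If no $m$ of the points $z_1,\dots,z_k$ are $r$-separated, there is a subset of fewer than $m$ of them such that all the others lie within $r$ of it. This has probability $O(r^{\sigma(k-m)})=O(\delta^4)$. On the complementary event, sum over the choices of $m$ indices, condition on the other points, and apply (7). ∎

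To prove Proposition 6(b), rescale so that $H_0=[0,1]$ and choose $t(z)$ as in Section 4. Put
$$\rho=\lceil T^{1/(2\ell)}\rceil^{-1},\qquad d=4\ell,\qquad T_j=\max(1,T\rho^j).$$
Partition $[0,1]$ into intervals $I=[h_0,h_0+\rho]$. In the coordinate $y=(h-h_0)/\rho$, the measure $M_0=\rho^{-1}M|_{I\times[1,2]}$ has a first marginal with uniformly bounded density.

Let $S$ be the function of Lemma 10 for $M_0$ and $\Gamma_j(y)=y^j$. For $z$ with law $\kappa$, set
$$V_j=\frac{T\rho^j}{T_j}\,t(z)\,\frac{\partial_h^jw(z,h_0)}{j!}.$$
By Taylor's formula, the contribution of $I$ to the integral in Proposition 6 is at most $\rho\,\big(\mathbb E|S(V)|+O(T^{-1})\big)$.

For $j\le\ell$ and large $T$, we have $T_j=T\rho^j\gtrsim T^{1/2}$. Condition on the $k$ negative summands of $W$ and apply Lemma 11. This gives $\Theta_{2k}(V)\lesssim T^{-2}$. Lemma 10(i) with $s=1$ now yields
$$(\mathbb E|S(V)|)^{2kp}\lesssim T^{-1+\varepsilon},$$
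uniformly in $I$. Summing over $I$ completes the proof. ∎

## 6. Translation surfaces

We use the theorem of Kerckhoff, Masur and Smillie [KMS]: on every translation surface, the flow in almost every direction is uniquely ergodic.

**Proof of Theorem 4.** Give $\Omega=X\times\mathbb R\times\{\pm\}$ the product of area, the Cauchy law and the uniform law. Consider the straight-line flow
$$\phi_t(x,h,\pm)=(x\pm t(h,1),\,h,\,\pm),$$
which is defined almost everywhere.

Identify $X_z$ with $X$ through $g_z$. Since $|g_z(h,1)|=|h-z|/\sqrt{\operatorname{Im}z}$, the geodesic flow of $X_z$ is $\phi^z$ with
$$w(z,h)=\frac{\sqrt{\operatorname{Im}z}}{|h-z|}.$$
The angular measure of $X_z$ is $d\theta=w(z,h)^2dh$. So its Liouville measure has a positive invariant density with respect to our measure. Multiplication by the square root of this density unitarily intertwines the two Koopman groups. Hence shear is the same property for both measures.

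It remains to check strong independence. The complex span of $w(z,\cdot)$ and its two first derivatives in $z$ is the span of $w$, $w/(h-z)$ and $w/(h-\bar z)$. Suppose that, for distinct $z_i\in\mathbb H$,
$$\sum_i\Big(\alpha_i+\frac{\beta_i}{h-z_i}+\frac{\gamma_i}{h-\bar z_i}\Big)\big((h-z_i)(h-\bar z_i)\big)^{-1/2}=0\qquad(h\in\mathbb R).$$
Continue this identity analytically along a path that tends to $z_i$ and avoids the other branch points. All terms except the $i$-th stay bounded, so $\beta_i=0$. The same argument at $\bar z_i$ gives $\gamma_i=0$, and then $\alpha_i=0$.

Theorem 1(b) now applies. By [KMS], the invariant functions are the functions of the direction, which gives the stated limit.

For billiards, let $X$ be the unfolding of $P$, scaled to area one. The unfolding of $\operatorname{diag}(1,b)P$ is homothetic to $X_{ib}$. The billiard flow is a factor of the geodesic flow of the unfolding, and shear passes to factors. ∎

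**Proof of Theorem 5.** Fix a Lipschitz function $f$ of mean zero, a sign $\pm$, and a compact interval $H_0$ with rational endpoints. For all but countably many $h$, the function $G_h(u)=f(x\pm u(h,1))$ is defined for all $u\ge0$. It suffices to prove that
$$\int_{H_0}G_h(tw(z,h))\,dh\to0\tag{8}$$
for $z$ outside a set of dimension at most $1$. Indeed, countably many such $f$ are dense among the continuous functions of mean zero, and the density $w(z,\cdot)^2$ is an $L^1$ limit of step functions with rational endpoints.

Unique ergodicity gives, for almost every $h$,
$$\sup_{u\ge0}\Big|\frac1L\int_u^{u+L}G_h\Big|\to0\qquad(L\to\infty).$$
By Egorov's theorem, it suffices to prove (8) with $H_0$ replaced by a Borel subset $B$ on which this convergence is uniform. We may also restrict $z$ to a compact set.

For $T\le t\le2T$, we have $tw(z,h)=TQ(h)^{-1/2}$, where
$$Q(h)=(T/t)^2\,|h-z|^2/\operatorname{Im}z .$$
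These $Q$ lie in a fixed compact set $\mathcal K\subset\mathbb R^3$ of positive definite quadratic polynomials. On $\mathcal K$, the root $z$ is a Lipschitz function of $Q$.

Let $\mathcal K'$ be a compact convex neighbourhood of $\mathcal K$ consisting of positive definite polynomials. Choose $\chi\in C_c^\infty(0,\infty)$ equal to $1$ at all values $Q(h)$ with $Q\in\mathcal K'$ and $h\in H_0$. Put
$$F_h(u)=\chi(u/T)\,G_h\big(T(u/T)^{-1/2}\big),\qquad A_T(Q)=\int_BF_h(TQ(h))\,dh.$$
The integral to be estimated is $A_T(Q)$. The functions $F_h$ are bounded and Lipschitz, uniformly in $h$ and $T$.

Fix $\delta>0$. On an interval of length $L$ meeting the support of $F_h$, the cutoff is constant up to $O(L/T)$. On the same interval, the argument of $G_h$ is affine up to $O(L^2/T)$, with slope of size comparable to $1$. Choose $L$ large and then $T$ large. Then, for all $h\in B$, every average of $F_h$ over an interval of length $L$ has modulus at most $\delta$.

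Let $K$ be a Schwartz function whose Fourier transform is compactly supported and equal to $1$ near $0$. Put $K_r(u)=r^{-1}K(u/r)$. The Lipschitz bound and the bound on averages give
$$\|F_h-F_h*K_\delta\|_\infty\lesssim\delta,\qquad\|F_h*K_{L/\delta}\|_\infty\lesssim\delta.$$
The function $F_h*(K_\delta-K_{L/\delta})$ has spectrum in a compact subset of $\mathbb R\setminus\{0\}$ that does not depend on $h$ or $T$. It is therefore a sum of $O_\delta(1)$ bounded functions with spectra in fixed intervals $\pm[c,2c]$.

Rescale $H_0$ to $[0,1]$ and apply Lemma 9 to each piece, with $d=2$, $s=1$ and all $T_j=cT$. By Chebyshev's inequality, there is $C$ independent of $\delta$ such that
$$\operatorname{Leb}\{Q\in\mathcal K':|A_T(Q)|>C\delta\}\lesssim_{\delta,\varepsilon}T^{-2+\varepsilon}.$$
Since $A_T$ is $O(T)$-Lipschitz, the set $\{Q\in\mathcal K:|A_T(Q)|>2C\delta\}$ is covered by $O_{\delta,\varepsilon}(T^{1+\varepsilon})$ balls of radius $1/T$. The same is then true of the corresponding set of $z$.

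The $z$ lying in infinitely many of these sets, for $T=2^n$, form a set of Hausdorff dimension at most $1$. Taking the union over a sequence $\delta\to0$ proves (8). ∎

## 7. Two limits on Theorem 1

Both examples are circle bundles $(h,y)\mapsto(h,y+tv(h))$ over $H=(0,1)$, so they belong to the class studied in [BS1]. We take $w=e^{zh}$ and $v>0$. The observable $e(y)$ is orthogonal to the invariant functions, and its correlation under $\phi^z$ is
$$C(z,t)=\int e\big(te^{zh}v(h)\big)\,d\nu(h).$$

**The exceptional set can be residual, even for Lebesgue measure $\nu$.** Let the sequence $(z_n)$ take each rational value infinitely often. Put $v_0=1$ and
$$v_n(h)=\frac{\lceil t_ne^{z_nh}v_{n-1}(h)\rceil}{t_ne^{z_nh}}.$$
Then $0\le v_n-v_{n-1}\le e^{|z_n|}/t_n$. If $t_n$ grows fast enough, $v_n$ converges uniformly to a measurable $v$ such that $t_ne^{z_nh}v(h)$ is within $1/10$ of an integer for all $n$ and $h$. So $\operatorname{Re}C(z,t_n)>1/2$ on an open neighbourhood $U_n$ of $z_n$. Hence $E$ contains the dense $G_\delta$ set $\limsup U_n$.

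**For a non-atomic $\nu$, every parameter can be exceptional.** Take $v=1$. Let $\nu$ be the natural measure on a Cantor set whose $n$-th generation consists of $2^n$ intervals of length $\ell_n$, where $n10^{2^n}\ell_n\to0$. Choose one point $h_i$ in each interval of generation $n$.

For any $z$, Dirichlet's theorem gives an integer $1\le j\le10^{2^n}$ such that all the numbers $jne^{zh_i}$ are within $1/10$ of integers. Therefore $\operatorname{Re}C(z,jn)\ge\cos(\pi/5)-o(1)$ as $n\to\infty$. So $E=\mathbb R$.
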